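# Scaling limits of planar minimal spanning trees have maximal degree three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimal spanning tree crosses an annulus of radii $r<R$ along four disjoint paths with probability at most $C(r/R)^{2+\eta}$, for some $\eta>0$. This holds on the square lattice, on the triangular lattice, and for the Euclidean minimal spanning tree of a Poisson process. Consequently, in every subsequential scaling limit, every point has degree at most three. This proves the conjecture of Aizenman, Burchard, Newman and Wilson that these limits have no branching of order greater than three and no pinching.

## 1. Introduction

We consider three weighted graphs with mesh $\delta$.

- **(Sq)** The lattice $\delta\mathbb Z^2$, with independent uniform labels on the edges as weights.
- **(Tri)** The triangular lattice of mesh $\delta$, with independent uniform labels on the vertices. The weight of an edge is the larger label at its ends, and ties are broken by the smaller label, as in [4].
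- **(Poi)** The complete graph on a planar Poisson process of intensity $\delta^{-2}$, with Euclidean lengths as weights.

In each case the edges are almost surely totally ordered. The minimal spanning tree $T_\delta$ consists of the edges whose ends are not joined by a path of smaller edges.

Aizenman, Burchard, Newman and Wilson [1] describe a scaling limit as a collection of continuous maps $f$ from finite trees $\tau$ into the compactified plane. They proved that subsequential limits exist for (Sq) and (Poi). The degree of $f$ at $x$ is $\sum_{\xi:f(\xi)=x}\deg_\tau(\xi)$, where interior points of links have degree two. The *degree of the limit* at $x$ is the supremum over the collection [1, Definition 8.1]. A branch point of order $k$ has degree at least $k$. A *pinching point*, through which a path passes twice without ending there, has degree at least four.

### Previous results

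Theorem 1.2 of [1] bounds the degrees by an unspecified constant. Remark 2 after that theorem conjectures that there is no branching of order greater than three and no pinching, for the uniform spanning tree, for (Sq) and for (Poi). Schramm [11] settled the case of the uniform spanning tree.

For minimal spanning trees, the best previous results are due to Garban, Pete and Schramm [4]. They proved that (Tri) has a unique scaling limit. For this limit, and for subsequential limits of (Sq), they proved that there is no pinching and that all degrees are at most **four**, with at most countably many points of degree four. Whether such points exist was left open; see also [5, Section 5]. For (Poi), I know of no improvement on the bound of [1].

### New results

Throughout, *disjoint* means vertex-disjoint, paths are also viewed as polygonal curves, and $B(z,r)$ is an open disc. Let $\mathcal A_k(z;r,R)$ be the event that $T_\delta$ contains $k$ disjoint paths, each meeting both $\overline B(z,r)$ and the complement of $B(z,R)$. All three theorems hold for each of the three models.

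**Theorem 1.** *There are $\eta>0$ and $C<\infty$ such that, for all $z\in\mathbb R^2$ and $0<\delta\le r<R$,*
$$\mathbb P\big(\mathcal A_4(z;r,R)\big)\le C\,(r/R)^{2+\eta}.$$

**Theorem 2.** *In every subsequential scaling limit, the maximal degree is almost surely exactly three. In particular, every branch point has order three and there are no pinching points.*

The crossing exponents of [1, Section 5] can be written as
$$\lambda^*(k)=\liminf_{n\to\infty}-\tfrac1n\log_2 a_k(n),\qquad a_k(n)=\limsup_{\delta\to0}\mathbb P\big(\mathcal A_k(0;1,2^n)\big).$$

**Theorem 3.** *If $k\ge1$ and $\lambda^*(k)<\infty$, then $\lambda^*(k+1)>\lambda^*(k)$.*

The closing remark of [1, Section 8] proposes to deduce Theorem 2 from strict monotonicity of $\lambda^*$ together with $\lambda^*(3)=2$. Neither was proved there. We do not prove $\lambda^*(3)=2$, and we do not exclude a path that ends at one of its own interior points. Instead we work with three crossings of an annulus that has one wired boundary.

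### Method

Fix a graph $S$ and its labels. The event that $S$ lies in the minimal spanning tree is monotone in the remaining labels, so it is negatively correlated with the existence of open paths avoiding $S$. On the other hand, a tree crossing that avoids another tree crossing must be open, at a suitable level, on most scales. Hence an extra crossing costs a power of $r/R$ (Section 3).

Section 4 uses this to show that four crossings have a strictly larger exponent than three crossings with a wired boundary. Section 5 shows that this strict inequality forces the latter exponent to be at least two.

The comparison of free and wired boundaries comes from [1], and Proposition 6 refines Lemma 5.2 there. Requiring a very likely event on most scales is a familiar device, used for example for geodesics in [6]. We use neither conformal invariance nor the value of any percolation arm exponent.

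## 2. Preliminaries

### 2.1. Conventions

Introduce an auxiliary length $h\ge\delta$. Let $G$ be the graph of the model with all edges longer than $h$ deleted; this deletion matters only in (Poi). Write $G[D]$ for the subgraph induced by the vertices in $D\subset\mathbb R^2$.

*Eventually* means whenever $h$ and $\delta/h$ are small enough, and $\overline{\lim}$ is the corresponding upper limit. These notions are invariant under scaling. Radii are fixed before the limit is taken, so $h$ is always much smaller than the radii in use. Constants $C$ may depend on auxiliary parameters such as $q,K,\kappa$, but not on $n,m,\delta,h,z$.

The *configuration in $D$* consists of the labels of $G[D]$, or of the Poisson points in $D$. Configurations in disjoint sets are independent. Write $\omega\preceq\omega'$ if $\omega'$ is obtained from $\omega$ by lowering labels or adding points. The words *increasing* and *decreasing* refer to this order. An edge is *$p$-open* if its weight is at most $p$.

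### 2.2. Minimal forests

Let $D,W\subset\mathbb R^2$. A *bypass* of an edge $e$ of $G[D]$ consists of edges of $G[D]$ smaller than $e$ that form either

- a path joining the ends of $e$, or
- two paths, possibly of length zero, joining the two ends of $e$ to $W$.

Let $F(D,W)$ be the spanning subgraph of $G[D]$ formed by the edges with no bypass, and put $F(D)=F(D,\varnothing)$. For bounded $D$, these are the edges of the minimal spanning forest of $G[D]$ with the vertices of $W$ identified. The following facts follow from the definition and Kruskal's algorithm. In (F1) and (F4), $D$ is bounded.

**(F1)** $F(D,W)$ is a forest, and each component has at most one vertex in $W$. A vertex joined to $W$ in $G[D]$ is joined to $W$ by a unique path in $F(D,W)$. Two vertices joined by a path, respectively a $p$-open path, in $G[D]$ are joined by such a path in $F(D)$.

**(F2)** If $D'\subset D$ and $W'\subset W$, every edge of $F(D,W)$ with both ends in $D'$ belongs to $F(D',W')$.

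**(F3)** Given a finite graph $S$, with its labels or its Poisson points held fixed, the event $\{S\subset F(D,W)\}$ is decreasing in the rest of the configuration.

**(F4)** If three vertices are joined to $W$ by disjoint paths in $F(D,W)$, and $W'\supset W$, then they are joined to $W'$ by disjoint paths in $F(D,W')$.

For (F4), note that the three vertices lie in different components of $F(D,W)$, hence of its subforest $F(D,W')$, and apply (F1).

We also need two geometric facts.

**(G1)** If edges $e,e'$ of $G$ meet as segments, their ends are connected to each other, using no further vertices, by edges no larger than $\max(e,e')$.

**(G2)** If an edge of $F(D)$ meets a $p$-open edge $e'$ of $G[D]$, one of its ends lies in the $p$-open cluster of $e'$ in $G[D]$. Edges of $F(D)$ meet only at common ends.

These are trivial on the lattices. In (Poi), suppose that $ab$ and $cd$ cross. Then $|ac|+|bd|<|ab|+|cd|$, which gives (G1). If $ab\in F(D)$ and $c,d\in D$, the angles $acb$ and $adb$ are acute, since otherwise $ab$ has a bypass. So one of the angles $cad$, $cbd$ is obtuse, and $a$ or $b$ is at distance less than $|cd|$ from both $c$ and $d$. This gives both parts of (G2).

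### 2.3. Crossings

Let $A(z;a,b)=\{x:a<|x-z|<b\}$ and $A(a,b)=A(0;a,b)$. Centres of annuli are taken to be lattice points, or points of $\delta\mathbb Z^2$ in (Poi), so that probabilities do not depend on the centre. For $A=A(z;a,b)$, put
$$\mathrm{In}(A)=\{x:|x-z|\le a+h\},\qquad \mathrm{Out}(A)=\{x:|x-z|\ge b-h\}.$$

A *crossing* of $A$ is a simple path in $G[A]$ from $\mathrm{In}(A)$ to $\mathrm{Out}(A)$. Every path in $G$ between these two sets contains a crossing. A *circuit* in $A$ is a closed walk in $G[A]$ with nonzero winding number about $z$.

Let $N(A)$ be the maximal number of disjoint crossings of $A$ in $F(A)$. By Menger's theorem, there is a set $X(A)$ of $N(A)$ vertices that meets every such crossing. We choose it as a function of the configuration in $A$.

We use five events, each determined by the configuration in $A$.

- $Q(A)$: $N(A)\ge4$.
- $I(A)$: $F(A,\mathrm{In}(A))$ contains three disjoint crossings.
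- $O(A)$: $F(A,\mathrm{Out}(A))$ contains three disjoint crossings.
- $I^+(A)$: $F(A)$ contains four disjoint crossings, three of which lie in $F(A,\mathrm{In}(A))$.
- $O^+(A)$: $F(A)$ contains four disjoint crossings, three of which lie in $F(A,\mathrm{Out}(A))$.

If $A'\subset A$ is a concentric annulus, (F2) and (F4) give
$$N(A)\le N(A'),\qquad I(A)\subset I(A'),\qquad O(A)\subset O(A').\tag{1}$$

For each of the five types $E$, define
$$\pi_E(n)=\overline{\lim}\ \mathbb P\big(E(A(1,2^n))\big),\qquad \alpha_E=\liminf_{n\to\infty}-\tfrac1n\log_2\pi_E(n)\in[0,\infty],$$
with $\pi_E(n)=1$ for $n\le0$. Our goal is to prove $\alpha_Q>2$.

### 2.4. Percolation inputs

We use the following standard results.

- *Harris's inequality.* An increasing event and a decreasing event are negatively correlated. For Poisson processes, see [9, Theorem 20.4].
- *Monotone coupling.* If $R$ is an increasing event of positive probability, there is a coupling of $\omega\sim\mathbb P$ and $\omega'\sim\mathbb P(\cdot\mid R)$ with $\omega\preceq\omega'$. For decreasing $R$, the order is reversed. This follows from Harris's inequality and Strassen's theorem [7].
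- *The BK inequality* [2, 3]. The probability of $k$ disjoint $p$-open crossings of an annulus is at most the $k$th power of the probability of one.
- *The Russo–Seymour–Welsh theorem at an arbitrary level.* For each integer $\rho\ge2$ there is a nondecreasing function $\psi_\rho:(0,1]\to(0,1]$, tending to $1$ at $1$, with the following property. If a square is crossed with probability at least $v$, then a rectangle of the same width and $\rho$ times the length is crossed lengthwise with probability at least $\psi_\rho(v)$. This holds for both open and dual crossings.

For the last statement, see [8, Theorem 1] for (Sq), and [10, Section 3.2] for (Tri), with rhombi and parallelograms. In (Poi), open and dual crossings lie respectively in the union of the discs of radius $p/2$ about the points and in its complement. This case follows by applying [8, Theorem 1], valid for every invariant positively associated bond percolation, to the edges of $\varepsilon\mathbb Z^2$ contained in the relevant set, and letting $\varepsilon\to0$. See also Comment 1 in [8].

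**Lemma 1.** *For every $q\in(0,1)$ there is $c\in(0,1)$ such that, eventually, there are deterministic levels $p^+$ and $p^-$ with these properties.*

*(a) With probability at least $1-q$, both $A(2,4)$ and $A(32,64)$ contain $p^+$-open circuits. With probability at least $c$, $A(8,16)$ has no $p^+$-open crossing.*

*(b) With probability at least $1-q$, $A(32,64)$ has no $p^-$-open crossing. With probability at least $c$, $A(8,16)$ contains a $p^-$-open circuit.*

*Proof.* By continuity in the level, choose $p^+$ so that a square (or rhombus) of side about $1/10$ has an open crossing with probability $1-\varepsilon$. The transverse dual crossing then has probability $\varepsilon$.

Each required circuit can be built from a bounded number of rectangle crossings. By the RSW theorem and Harris's inequality, the two open circuits have probability at least $1-q$ if $\varepsilon=\varepsilon(q)$ is small. A dual circuit in $A(9,15)$ has probability at least some $c(\varepsilon)>0$. This gives (a). For (b), exchange the roles of open and dual.

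In (Poi), these levels are $O(\delta)$, because crossing probabilities tend to one when $p/\delta$ is a large constant. Thus $p^\pm\le h$ eventually, and deleting long edges has no effect. ∎

By scaling, the lemma applies at each fixed scale $s$, with the same $c$ and with levels depending on $s$.

## 3. The cost of an extra crossing

**Lemma 2.** *Let $A\supset A(s,128s)$ be an annulus centred at $0$. Suppose that $A(2s,4s)$ and $A(32s,64s)$ contain $p$-open circuits. If $\gamma,\gamma'$ are disjoint crossings of $A$ in $F(A)$, then $\gamma$ contains a $p$-open crossing of $A(8s,16s)$.*

*Proof.* The curve $\gamma$ meets both circuits. By (G2), it has vertices $a,b$, within distance $h$ of the inner and outer circuit respectively, that lie in the $p$-open clusters of those circuits in $G[A]$. Choose $a',b'$ on $\gamma'$ in the same way.

By (F1), $F(A)$ contains a walk from $a$ to $b$ made of a $p$-open path from $a$ to $a'$, a part of $\gamma'$, and a $p$-open path from $b'$ to $b$. Since $F(A)$ is a forest, every edge of $\gamma$ between $a$ and $b$ lies on this walk. None of these edges lies on $\gamma'$, so all are $p$-open. ∎

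The next lemma is a variant of the crossing bounds in [1].

**Lemma 3.** *For every annulus $A$ and every $K<\infty$, we have $\overline{\lim}\ \mathbb P(N(A)\ge m)\le Cm^{-K}$ for all $m\ge1$. The constant depends only on $K$ and the ratio of the radii of $A$.*

*Proof.* For $k\ge2$, Lemmas 1 and 2 and the BK inequality give, eventually,
$$\mathbb P\big(N(A(1,128))\ge k\big)\le q+(1-c)^k.$$
Choose $q$, and then $k$, to make this at most $128^{-K-1}$. By (1) and independence,
$$\overline{\lim}\ \mathbb P\big(N(A(z;r,R))\ge k\big)\le(128r/R)^{K+1}.$$

Scale $A$ to have width $4$. For large $m$, cover its middle circle by $\ell=\lfloor m/k\rfloor$ discs $B(z,C/\ell)$. If $N(A)\ge m$, one of these discs meets $k$ disjoint crossings. By (F2), its centre satisfies $N(A(z;C/\ell,1))\ge k$. A union bound finishes the proof. ∎

The following lemma is the main estimate.

**Lemma 4.** *For every $K>0$ there are $\beta>0$ and $C<\infty$ such that, for each $n\ge1$, the following holds eventually.*

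*Let $A=A(1,2^n)$ and $H=F(D,W)$, where $D\supset A$ and $W$ are deterministic. Let $\mathcal S$ be a family of finite straight-line graphs in the plane, depending measurably on the configuration outside $A$ only. Let $Z$ be the number of members of $\mathcal S$ that are subgraphs of $H$. Let $\mathcal E$ be the event that some such member $S$ contains a crossing of $A$, and that $F(A)$ contains a crossing of $A$ disjoint from $S$. Then*
$$\mathbb P(\mathcal E)\le C2^{-Kn}+C2^{-\beta n}\,\mathbb E Z.$$

*Proof.* Define $q$ by $2\sqrt q=2^{-7K}$, and take $c$ from Lemma 1. Put $k=\lfloor n/7\rfloor$. For $0\le i<k$, let $s_i=128^i$, let $p_i$ be the level $p^+$ at scale $s_i$, and put
$$M_i=A(8s_i,16s_i),\qquad M=\bigcup_i M_i.$$

Let $J$ be the set of $i$ for which both $A(2s_i,4s_i)$ and $A(32s_i,64s_i)$ contain $p_i$-open circuits. By independence,
$$\mathbb P(|J|<k/2)\le 2^kq^{k/2}\le C2^{-Kn}.\tag{2}$$
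Let $\mathcal G$ be the $\sigma$-field generated by everything except the configuration in $M$. Both $J$ and $\mathcal S$ are $\mathcal G$-measurable.

Let $B_S$ be the event that, for every $i\in J$, the annulus $M_i$ has a $p_i$-open crossing disjoint from $S$. Let $Z'$ count the $S\in\mathcal S$ for which $S\subset H$ and $B_S$ holds. By (F2) and Lemma 2, $\mathcal E$ implies $Z'\ge1$. We claim that
$$\mathbb E[Z'\mid\mathcal G]\le(1-c)^{|J|}\,\mathbb E[Z\mid\mathcal G].\tag{3}$$

*On the lattices,* fix $S$ and condition on $\mathcal G$ and on the labels of $S$. By (F3), $\{S\subset H\}$ is decreasing in the remaining labels. The event $B_S$ is increasing and does not depend on the labels of $S$. By Lemma 1(a) and the independence of the configurations in the $M_i$, its conditional probability is at most $(1-c)^{|J|}$. Apply Harris's inequality, integrate over the labels of $S$, and sum over $S$. This gives (3).

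*In (Poi),* the multivariate Mecke formula [9, Theorem 4.4] gives
$$\mathbb E[Z'\mid\mathcal G]=\sum_{j\ge0}\frac{\delta^{-2j}}{j!}\int_{M^j}\sum_S\mathbb P\Big(S\subset H\big(\omega\cup\{v_1,\dots,v_j\}\big),\ \omega\in B_\varnothing\ \Big|\ \mathcal G\Big)\,dv.$$
The inner sum is over those $S\in\mathcal S$ whose vertices in $M$ are exactly $v_1,\dots,v_j$, and whose other vertices are points of $\omega$ outside $M$. The event $B_\varnothing$ appears because a crossing of $M_i$ is disjoint from $S$ exactly when it uses none of the added points.

The first event in the probability is decreasing in $\omega\cap M$. The second is increasing and has conditional probability at most $(1-c)^{|J|}$. Harris's inequality and the Mecke formula for $Z$ give (3).

Finally, (3) yields
$$\mathbb P(\mathcal E)\le\mathbb P(|J|<k/2)+(1-c)^{k/2}\,\mathbb EZ.$$
Together with (2), this proves the lemma. ∎

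## 4. Four crossings compared with three

**Proposition 5.** *If $\alpha_I<\infty$, then $\alpha_{I^+}>\alpha_I$. If $\alpha_O<\infty$, then $\alpha_{O^+}>\alpha_O$.*

*Proof.* Take $K=\alpha_I+1$, let $\beta$ be given by Lemma 4, and put $\kappa=\beta/4$. Set
$$A=A(1,2^n),\quad D=A(1,2^{n+1}),\quad W=\mathrm{In}(A),\quad X=X\big(A(2^n,2^{n+1})\big),$$
and $H=F(D,W)$. If $|X|\le2^{\kappa n}$, let $\mathcal S$ consist of all unions of three disjoint paths from $X$ to $W$. Otherwise let $\mathcal S$ be empty.

Each vertex has at most one path to $W$ in $H$. Moreover, by (F2), a member of $\mathcal S$ contained in $H$ implies $I(A)$. Hence
$$Z\le2^{3\kappa n}\,\mathbf 1_{I(A)}.$$

Suppose that $I^+(D)$ holds and $|X|\le2^{\kappa n}$. By (F2), each of the three crossings in $H$ meets $X$. Their portions from $X$ to $W$ form a member of $\mathcal S$, and the fourth crossing shows that $\mathcal E$ holds. Lemmas 3 and 4 therefore give
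$$\pi_{I^+}(n+1)\le C2^{-Kn}+C2^{-\beta n/4}\,\pi_I(n).$$
This proves the first statement.

The second is proved in the same way, with $K=\alpha_O+1$, $D=A(\tfrac12,2^n)$, $W=\mathrm{Out}(A)$ and $X=X(A(\tfrac12,1))$. ∎

**Proposition 6.** $\alpha_Q\ge\min(\alpha_{I^+},\alpha_{O^+})$.

*Proof.* Let $A=A(1,2^n)$. Suppose that $F=F(A)$ contains disjoint crossings $\gamma_1,\dots,\gamma_4$, with inner ends $y_i$ and outer ends $x_i$.

Call an edge of $F$ *$j$-inner* if both its ends lie in $\{|x|\le2^j+h\}$, and *$j$-outer* otherwise. Let $k_j$ be the number of classes into which $y_1,\dots,y_4$ fall under connection by $j$-inner edges. Let $l_j$ be the corresponding number for $x_1,\dots,x_4$ and $j$-outer edges. Then
$$k_j+l_j\ge5.\tag{4}$$

To see this, contract each $\gamma_i$ to a vertex $g_i$. The result is a forest, so the vectors $\mathbf 1_u-\mathbf 1_v$ associated with its edges $uv$ are linearly independent. In particular, the spans of the inner and of the outer edge vectors meet only in $0$. These spans contain subspaces of dimensions $4-k_j$ and $4-l_j$ of the three-dimensional space spanned by the vectors $\mathbf 1_{g_i}-\mathbf 1_{g_{i'}}$. Hence $8-k_j-l_j\le3$, which is (4).

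Let $j$ be the largest index in $\{1,\dots,n\}$ with $k_j\ge3$, or $j=0$ if there is none.

*If $j\ge1$, then $O^+(A(1,2^j))$ holds.* Put $W=\mathrm{Out}(A(1,2^j))$. Let $\tau_i$ be the part of $\gamma_i$ from $y_i$ to its first vertex in $W$. Let $\sigma_i$ be the path from $y_i$ to $W$ in $F(A,W)\subset F$. Both are crossings of $A(1,2^j)$ made of $j$-inner edges.

Renumber so that $y_3,y_4$ is the only pair that might lie in the same class. Then the three sets
$$\sigma_1,\qquad\sigma_2,\qquad\sigma_3\cup\tau_3\cup\sigma_4\cup\tau_4$$
are disjoint.

We claim that $\sigma_3\cap\tau_4=\varnothing$ or $\sigma_4\cap\tau_3=\varnothing$. Otherwise, consider the shortest path in $F$ from $\tau_3$ to $\tau_4$. It has at least one edge, and $\sigma_3$ and $\sigma_4$ traverse it in opposite directions. This is impossible, because both follow the orientation of $F(A,W)$ towards $W$.

By symmetry, assume $\sigma_3\cap\tau_4=\varnothing$. By (F2), the crossings $\sigma_1,\sigma_2,\sigma_3,\tau_4$ witness $O^+(A(1,2^j))$.

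*If $j+1<n$, then $I^+(A(2^{j+1},2^n))$ holds.* Indeed, $l_{j+1}\ge3$ by (4). Repeat the preceding argument, starting from the $x_i$, with $W=\mathrm{In}(A(2^{j+1},2^n))$. The paths now consist of $(j+1)$-outer edges.

The two annuli are disjoint, so
$$\pi_Q(n)\le\sum_{j=0}^n\pi_{O^+}(j)\,\pi_{I^+}(n-j-1).$$
The proposition follows. ∎

## 5. Three crossings with a wired boundary

**Proposition 7.** *Let $E\in\{I,O\}$. If $\alpha_E<\alpha_Q$, then $\alpha_E\ge2$.*

*Proof.* Fix $\kappa\in(0,1/10)$. For large $n$, put
$$m=\lfloor\kappa n\rfloor,\qquad r=2^{-n},\qquad u=2^mr,\qquad t=2^{2m}r\le\tfrac12.$$
Let $D=B(0,4)$, $W=\{|x|\ge3\}$ and $X=X(A(2,3))$. For a centre $z\in B(0,1)$, define three events.

- $J_I(z)$: there are three vertices of $X$ in one component of $F(D)$ such that the path in $F(D)$ between any two of them has a vertex in $B(z,u)$.
- $J_O(z)$: there are three components of $F(D,W)$, each having a vertex in $W$ and a vertex in $B(z,u)$.
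- $L(z)$: $|X|\le2^m$, and $Q(A(z;u,t))$ fails.

By (F2), each component in $J_O(z)$ contains a vertex of $X$. Thus in both cases $J_E(z)$ is witnessed by a triple of vertices of $X$.

We first bound the probability of $J_E(z)\cap L(z)$ by counting. We then show that a local modification turns $E(A(z;r,8))$ into $J_E(z)$.

**Step 1: counting.** Fix the configuration and a triple in $X$. We claim that the set of $z$ for which this triple witnesses $J_E(z)$, while $Q(A(z;u,t))$ fails, is covered by two closed discs of radius $2t$.

*Case $E=I$.* Let $v$ be the median of the triple in the forest $F(D)$. At least two of the three legs from $v$ to the triple have a vertex in $B(z,u)$. If $v\notin B(z,t)$, each of these two legs contains two disjoint crossings of $A(z;u,t)$. The four crossings avoid $v$, so they are disjoint, and $Q(A(z;u,t))$ holds by (F2). Therefore $z\in B(v,t)$.

*Case $E=O$.* Let $\Sigma_1,\Sigma_2,\Sigma_3$ be the three components. It suffices to rule out three admissible points $z_1,z_2,z_3$ at mutual distances greater than $2t$. Suppose they exist, and let $P_{ij}$ be a path in $\Sigma_i$ from its vertex in $W$ to a vertex in $B(z_j,u)$.

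For $l\ne j$, both ends of $P_{ij}$ lie outside $B(z_l,t)$. If $P_{ij}$ met $\overline B(z_l,u)$, it would contain two disjoint crossings of $A(z_l;u,t)$. The other two components each supply one more, so $Q(A(z_l;u,t))$ would hold. Thus $P_{ij}$ avoids $\overline B(z_l,u)$.

Stop each curve $P_{ij}$ when it first meets $\overline B(z_j,u)$. By (G2), the three trees $\bigcup_jP_{ij}$ are disjoint subsets of the plane. Each touches each of the three disjoint discs at a single boundary point. This gives a planar graph with a $K_{3,3}$ minor, a contradiction.

The claim is proved. Writing $\operatorname{Av}_z$ for the average over the lattice centres in $B(0,1)$, we obtain, eventually,
$$\operatorname{Av}_z\mathbb P\big(J_E(z)\cap L(z)\big)\le C2^{3m}t^2=C2^{7m-2n}.\tag{5}$$

**Step 2: a monotone modification.** Put $k=\lfloor m/7\rfloor$. Choose $q=q(\kappa)$ so small that $q^k\le C2^{-3n}$, and take $c$ from Lemma 1.

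Fix $z$. For $0\le i<k$, put $s=128^ir$, so that $128s\le u$. Define events $V_i$ and $R_i$ as follows, using the levels of Lemma 1 at scale $s$.

| Case | Level | $V_i$, an event in $A(z;32s,64s)$ | $R_i$, an event in $A(z;8s,16s)$ |
|---|---|---|---|
| $E=I$ | $p=p^-$ | there is no $p$-open crossing | there is a $p$-open circuit |
| $E=O$ | $p=p^+$ | there is a $p$-open circuit | there is no $p$-open crossing |

The events $V_i$ are independent, $\mathbb P(V_i)\ge1-q$, and $\mathbb P(R_i)\ge c$.

Couple $\omega\sim\mathbb P$ and $\omega'\sim\mathbb P(\cdot\mid R_i)$ so that they differ only in $A(z;8s,16s)$, with $\omega\preceq\omega'$ if $E=I$ and $\omega'\preceq\omega$ if $E=O$. Write $F$ and $F'$ for the forests in $\omega$ and $\omega'$. We claim that
$$\omega\in E(A(z;r,8))\cap V_i\quad\Longrightarrow\quad\omega'\in J_E(z).\tag{6}$$
Put $A=A(z;r,8)$ and $D_z=D\setminus\overline B(z,r)\subset A$.

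*Case $E=I$.* Let $H=F(D_z,\mathrm{In}(A))$, and let $\Gamma$ be the circuit given by $R_i$ in $\omega'$.

Follow each of the three crossings of $A$ in $\omega$ from its inner end to its first vertex in $X$. By (F2), this vertex is reached before the crossing leaves $B(0,3)$. Call these vertices $x_1,x_2,x_3$.

The three initial segments lie in $H$ and have distinct ends in $\mathrm{In}(A)$. So $x_1,x_2,x_3$ lie in different components of $H$. The segments are also present in $\omega'$, where they all meet $\Gamma$. By (G1) and (F1), $x_1,x_2,x_3$ lie in one component of $F'(D)$.

To prove (6), it now suffices to show that every edge $f$ of $F'(D)$ with both ends outside $B(z,u)$ belongs to $H$. The modification does not affect $f$. If $f\notin H$, then $f$ has a bypass for $(D_z,\mathrm{In}(A))$ in $\omega$, and the edges of this bypass are still smaller than $f$ in $\omega'$.

Since $f\in F'(D)$, the bypass cannot be a path joining the ends of $f$. So it consists of two paths to $\mathrm{In}(A)$. These cross $A(z;32s,64s)$, and $V_i$ implies that $f$ is not $p$-open. Thus every edge of $\Gamma$ is smaller than $f$ in $\omega'$. Both paths meet $\Gamma$, so by (G1) the ends of $f$ are joined in $D$ by smaller edges of $\omega'$. This contradicts $f\in F'(D)$.

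*Case $E=O$.* Let $H=F(D_z,W)$, and let $\Gamma$ be the circuit given by $V_i$.

Since $W\supset\mathrm{Out}(A)$, (F4) gives three disjoint paths in $F(A,W)$ from $\mathrm{In}(A)$ to $W$. Only their last vertices are in $W$, so they lie in $D_z$, and hence in $H$. Keep the part of each path from its last vertex in $B(z,u)$ onwards.

It suffices to show that every edge $f$ of these parts lies in $F'(D,W)$. Indeed, the parts have distinct ends in $W$, so they then lie in different components of that forest.

Again the modification does not affect $f$. Suppose that $f$ has a bypass for $(D,W)$ in $\omega'$. This is also a bypass for $(D,W)$ in $\omega$. Since $f\in H$, one of its paths has a vertex in $\overline B(z,r)$. That path crosses $A(z;8s,16s)$ in $\omega'$, so $R_i$ implies that $f$ is not $p$-open. Thus every edge of $\Gamma$ is smaller than $f$.

The ends of the paths in the bypass lie outside $B(z,100s)$. In each path that meets $\Gamma$, use (G1) to replace the portion between the first and last edges meeting $\Gamma$ by a route along $\Gamma$. The resulting bypass in $\omega$ avoids $\overline B(z,r)$, contradicting $f\in H$.

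This proves (6). The modification does not affect $L(z)$, and the law of $\omega'$ has density at most $1/c$ with respect to $\mathbb P$. Therefore
$$\mathbb P\big(E(A(z;r,8))\cap V_i\cap L(z)\big)\le c^{-1}\,\mathbb P\big(J_E(z)\cap L(z)\big).\tag{7}$$

**Step 3: comparing exponents.** If $E(A(z;r,8))$ holds, then at least one of the following occurs.

1. All the $V_i$ fail, or $|X|>2^m$.
2. The event $Q(A(z;u,t))$ holds. By (1), so do $E(A(z;r,u))$ and $E(A(z;t,8))$, and these three events are independent.
3. The event $V_i\cap L(z)$ holds for some $i$.

Bound the first alternative by the choice of $q$ and Lemma 3, and the third by (7). Averaging over $z$ and using (5) gives
$$\pi_E(n+3)\le C2^{-3n}+\pi_E(m)\,\pi_Q(m)\,\pi_E(n+3-2m)+Cn\,2^{7m-2n}.$$
Consequently,
$$\alpha_E\ge\min\big\{(1-\kappa)\alpha_E+\kappa\alpha_Q,\ 2-7\kappa\big\}.$$
Since $\alpha_E<\alpha_Q$, the first entry in the minimum exceeds $\alpha_E$. Hence $\alpha_E\ge2-7\kappa$. Let $\kappa\to0$. ∎

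**Corollary 8.** $\alpha_Q>2$.

*Proof.* Put $\mu=\min(\alpha_I,\alpha_O)$. Trivially $\alpha_{I^+}\ge\alpha_I$ and $\alpha_{O^+}\ge\alpha_O$. If $\mu=\infty$, Proposition 6 gives $\alpha_Q=\infty$. Otherwise, Propositions 5 and 6 give $\alpha_Q>\mu$. Proposition 7, applied to the type attaining the minimum, then gives $\mu\ge2$. ∎

## 6. Proofs of the theorems

In (Poi), the open disc whose diameter is an edge of $T_\delta$ contains no Poisson point. So if an edge of $T_\delta$ longer than $h$ passes through a point $x$, there is an empty disc of diameter $h$ whose closure contains $x$. For $R\ge h$,
$$\mathbb P\big(B(z,R)\text{ contains an empty disc of diameter }h\big)\le C(R/h)^2e^{-c_0h^2/\delta^2},\tag{8}$$
with an absolute constant $c_0>0$.

### Proof of Theorem 1

By Corollary 8, we can fix $\eta>0$ and $n\ge1$ such that
$$\pi_Q(n)<\theta:=2^{-(2+\eta)(n+2)}.$$
After changing $r$ and $R$ by bounded factors, we may assume that $z$ is a lattice centre.

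For $s\ge\delta$, take $h=\sqrt{s\delta}$ and put $\widehat A_s=A(z;s/2,2^{n+1}s)$. Let $U_s$ be the event that $Q(A(z;s,2^ns))$ holds or, in (Poi), that $\widehat A_s$ contains an empty disc of diameter $h$. This event depends only on the configuration in $\widehat A_s$. By scaling and (8), there is a large constant $s_0$ such that
$$\mathbb P(U_s)\le\theta\qquad\text{for all }s\ge s_0\delta.$$

If $s\ge s_0\delta$ and $\widehat A_s\subset A(z;r,R)$, then $\mathcal A_4(z;r,R)\subset U_s$. Indeed, in the absence of an empty disc, all edges of $T_\delta$ meeting the closure of $A(z;s,2^ns)$ have length at most $h$. The four paths then contain four disjoint crossings of this annulus. These lie in $F(A(z;s,2^ns))$ by the definition of $T_\delta$.

Since $r\ge\delta$, we can choose at least $\log_2(R/r)/(n+2)-C$ disjoint annuli $\widehat A_s$ of this kind. Independence gives the theorem. ∎

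### Proof of Theorem 3

Take $K=\lambda^*(k)+1$, let $\beta$ be given by Lemma 4, and put $\kappa=\beta/(4k)$. Let $h=\sqrt\delta$ and $H=F(\mathbb R^2)$. Then $H$ consists of the edges of $T_\delta$ of length at most $h$. By (8), with probability tending to one it contains all edges of $T_\delta$ that meet any given bounded set.

Let $X=X(A(\frac12,1))$ and $Y=X(A(2^n,2^{n+1}))$. If both sets have size at most $2^{\kappa n}$, let $\mathcal S$ consist of all unions of $k$ disjoint paths from $X$ to $Y$. Otherwise let $\mathcal S$ be empty. A path in the forest $H$ is determined by its ends, so
$$Z\le2^{2k\kappa n}\,\mathbf 1_{\mathcal A_k(0;1,2^n)}.$$

Every crossing of $A(\frac12,2^{n+1})$ in $H$ meets both $X$ and $Y$. Hence, when the size bounds hold, $k+1$ disjoint crossings imply the event $\mathcal E$ of Lemma 4. Lemmas 3 and 4 give
$$a_{k+1}(n+2)\le C2^{-Kn}+C2^{-\beta n/2}a_k(n).$$
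Thus $\lambda^*(k+1)\ge\lambda^*(k)+\min(1,\beta/2)$. ∎

### Proof of Theorem 2

We use two results of [1], both stated there for general systems of random trees. By [1, Theorem 5.4], every limiting measure inherits the crossing bounds with exponents $\lambda^*(k)$. By [1, Lemma 8.2(ii)], if $\lambda^*(k)>2$, these bounds imply that almost surely every point of the plane has degree less than $k$.

Theorem 1 gives $\lambda^*(4)\ge2+\eta$. Hence all degrees are at most three, which excludes both pinching and branching of order greater than three.

It remains to see that degree three is attained. Since $\lambda^*(1)=0$, Theorem 3 gives $\lambda^*(2)>0$. So any fixed point almost surely has degree less than two. Fix three distinct points and take a tree of the limit that spans them. If one of its three legs were constant, one of the three points would have degree at least two. Almost surely, therefore, all three legs are nonconstant, and they meet at a branch point. ∎
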